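\documentclass[leqno,10pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{itheorem}{Theorem}
\newtheorem{icorollary}[itheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\bs}{\backslash}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\PU}{PU}

\begin{document}
\title{Cones of special subvarieties of Shimura varieties of abelian type and positivity of Hecke eigenvalues}
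\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\scshape Abstract.\ }
We show that on a Shimura variety of abelian type, for instance on $\mathcal A_g$, the cohomology classes of all special subvarieties of a given dimension generate a rational polyhedral cone. The level may be any arithmetic group, congruence or not. The main step is that a system of Hecke eigenvalues in the cohomology of a classical group is essentially trivial if all its members are non-negative. As applications we obtain polyhedrality for every ball quotient of finite volume, and we complete every special subvariety to an effective special cycle with tautological class. We also prove Zuffetti's conjectures on Fourier coefficients of Siegel modular forms and on special cycles of codimension two in the Chow group.

\section*{Introduction}

\subsubsection*{Cones of special subvarieties}

A Shimura variety usually contains infinitely many special subvarieties of a given dimension. We study the question whether finitely many of them generate the cone spanned by all of them.

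For the Noether--Lefschetz divisors on the moduli space of K3 surfaces this was asked by Peterson. Bruinier and M\"oller \cite{BM} gave a positive answer, more generally for primitive Heegner divisors attached to lattices that split off two hyperbolic planes. Zuffetti determined the accumulation rays in codimension two for unimodular lattices (\cite{Zu1}, \cite{Zu2}) and conjectured polyhedrality for the special cycles in that case. These works concern orthogonal groups, and the polyhedrality results in them rest on the modularity of generating series. No such series is available for arbitrary special subvarieties.

Let $(G,X)$ be a Shimura datum with $G$ adjoint, let $D$ be a connected component of $X$, let $\Gamma\subset G(\Q)^+$ be an arithmetic subgroup, and put $S=\Gamma\bs D$ and $n=\dim S$. We say that $S$ is of \emph{pre-abelian type} if $D$ is a component of $X_1$ for a Shimura datum $(G_1,X_1)$ of Hodge type with $G_1^{\rm ad}=G$. Every connected component of a Shimura variety of abelian type is of this form. A special subvariety $Z\subseteq S$ is totally geodesic. For every totally geodesic subvariety $Z$ of dimension $d\ge1$ we define the \emph{normalized class}
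\[
u(Z)=[Z]/\vol(Z)\in H^{2n-2d}(S,\R).
\]

\begin{itheorem}[Theorem~\ref{Main}]\label{IntroMain}
Let $S$ be of pre-abelian type and let $d\geq1$. There are finitely many special subvarieties $Z_1,\dots,Z_m$ of dimension $d$ such that $u(Z)$ lies in the convex hull of $u(Z_1),\dots,u(Z_m)$ for every totally geodesic subvariety $Z$ of dimension $d$. In particular
\[
[Z]=a_1[Z_1]+\dots+a_m[Z_m]\qquad\text{with }a_i\in\Q_{\ge0}.
\]
\end{itheorem}

There is no hypothesis on $d$, on the groups that define the subvarieties, or on the compactness of $S$, and $\Gamma$ need not be a congruence subgroup. The proof gives no bound for $m$. It does not cover Shimura varieties that are not of pre-abelian type, such as those of type $E_6$ or $E_7$.

\subsubsection*{Positivity of Hecke eigenvalues}

The argument of Bruinier and M\"oller has two parts: the generators converge to a single ray, and this ray lies in the interior of the cone. We keep this division and proceed in three steps.

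\paragraph*{1. Limits.}
By the theorem of Mozes and Shah \cite{MS}, in the form used by Clozel and Ullmo \cite{CU}, every sequence of normalized classes has a subsequence converging to a class attached to a semisimple subgroup $L\subseteq G$. Limits of cycle classes were computed by equidistribution in \cite{KM}, \cite{TT} and \cite{Zu2}. In our generality $L$ need not be of Hermitian type (Subsection~\ref{NonHerm}), but we show that its simple factors are classical.

\paragraph*{2. Boundary points.}
If the limit were on the boundary of the relevant convex set, the theorem of Perron and Frobenius would produce a non-trivial system of Hecke eigenvalues for $L$ all of whose members are non-negative.

\paragraph*{3. Non-negative eigenvalues.}
At each prime there are many non-negative spherical functions. There are also many automorphic forms with non-negative eigenvalues at all primes, namely spherical Eisenstein series with real parameter. The point is that this does not happen in cohomology.

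\begin{itheorem}[Theorem~\ref{Positivity}]\label{IntroPos}
Consider a system of eigenvalues of the unramified Hecke operators at the split places of a classical adjoint group that occurs in the cohomology of a congruence quotient. If all eigenvalues are non-negative, then at almost all of these places its pullback to the simply connected cover is the system of the trivial representation.
\end{itheorem}

The proof uses the weak transfer to general linear groups, established by Shin \cite{Shin} following Arthur. Shin assumes the twisted weighted fundamental lemma, which has since been proved in the preprint \cite{HD} of Halleck-Dub\'e. Theorems~\ref{IntroMain} and~\ref{IntroPos} and Corollary~\ref{IntroCor} depend on this work.

\subsubsection*{Applications}

A class on $S$ is called \emph{tautological} if it is a polynomial in Chern classes of automorphic vector bundles.

\begin{icorollary}[Corollary~\ref{Taut}, Corollary~\ref{Ball}]\label{IntroCor}
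\leavevmode
\begin{enumerate}
\item[(1)] If $S$ is of pre-abelian type, every special subvariety of positive dimension is a component of an effective cycle with special components whose class is tautological.
\item[(2)] For every lattice in $\PU(n,1)$, arithmetic or not, the classes of the totally geodesic subvarieties of a given dimension of the ball quotient generate a rational polyhedral cone.
\end{enumerate}
\end{icorollary}

Our criterion for finite generation allows infinitely many accumulation rays, and it allows them to lie on proper faces. This also settles the two conjectures stated in the introduction of \cite{Zu1}, which were verified there for $k\le38$ and $b\le74$. The proof does not use the transfer.

\begin{itheorem}[Theorem~\ref{Zuffetti}]
Let $k>4$ and $k\equiv2\bmod 4$. The Fourier coefficients with positive definite index generate a polyhedral cone in the dual of the space of Siegel modular forms of genus $2$ and weight $k$. For an even unimodular lattice of signature $(b,2)$ with $b>2$, the special cycles of codimension $2$ generate a polyhedral cone in the rational Chow group of the associated Shimura variety.
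\end{itheorem}

\subsubsection*{Structure of the paper}

Section~\ref{CONV} contains two lemmas on convex cones. In Section~\ref{LIM} we determine the limits of normalized classes. Section~\ref{HECKE} is independent of Shimura varieties and proves Theorem~\ref{IntroPos}. The two parts are combined in Section~\ref{MAIN}. Sections~\ref{APP} and~\ref{EX} contain the applications and examples.

\subsection*{Notation}

The identity component of a Lie group $H(\R)$ is $H(\R)^+$, and $H(\Q)^+=H(\Q)\cap H(\R)^+$. Gothic letters denote real Lie algebras. A connected semisimple $\Q$-group is of \emph{non-compact type} if none of its $\Q$-simple factors has a compact group of real points. It is \emph{classical} if its adjoint group is $\prod_j\Res_{F_j/\Q}L_j$, where each $L_j$ is absolutely simple of type $A$, $B$, $C$ or $D$ and is not a triality form of $D_4$.

We fix an invariant K\"ahler metric on $D$. A point $x\in D$ is a homomorphism $\mathbb S\to G_\R$. It defines a Cartan involution $\theta_x$ and a complex structure $J$ on the $(-1)$-eigenspace $\fp_x=T_xD$. We identify $H^{2n-2d}(S,\R)$ with the dual of $H^{2d}_c(S,\R)$. Subvarieties are closed and irreducible.

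\section{Convex Cones}\label{CONV}

All vector spaces in this section are real and of finite dimension. We will use the separation theorem in the following form. A point $\beta$ lies in the relative interior of a non-empty convex set $C$ if and only if every linear form $\phi$ with $\phi\ge\phi(\beta)$ on $C$ satisfies $\phi=\phi(\beta)$ on $C$. If $C$ is a cone and $\beta$ lies in its closure, the forms in question are those with $\phi\ge0$ on $C$ and $\phi(\beta)=0$.

The first lemma extends the criterion in \cite[\S3]{BM}.

\begin{lemma}\label{Criterion}
Let $A$ be a countable subset of a vector space. Suppose that every sequence in $A$ has a subsequence $(a_i)$ with the following property: there are a set $B\subseteq A$ containing all $a_i$ and numbers $t_i>0$ such that $t_ia_i$ converges to a point in the relative interior of the cone generated by $B$. Then the cone generated by $A$ is generated by a finite subset of $A$.
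\end{lemma}

\begin{proof}
Write $A$ as an increasing union of finite sets $A_i$. If the claim fails, we find $a_i\in A$ outside the cone generated by $A_i$. Pass to a subsequence as in the hypothesis and let $\beta$ be the limit. In the linear span of $B$, the point $\beta$ is interior to a simplex with vertices in the cone generated by $B$. For large $i$ this simplex lies in the cone generated by $A_i$ and contains $t_ia_i$. This is a contradiction.
\end{proof}

\begin{lemma}[Perron--Frobenius]\label{PF}
Let $N\neq0$ be a closed convex cone that contains no line. A commuting family of endomorphisms preserving $N$ has a common eigenvector in $N$, and the eigenvalues are non-negative.
\end{lemma}

\begin{proof}
We use induction on the dimension of the ambient space. If all members of the family are scalar, any non-zero element of $N$ will do. Otherwise let $T$ be a non-scalar member. Brouwer's theorem, applied to the action of $1+T$ on the space of rays of $N$, gives an eigenvector of $T$ in $N$. The corresponding eigenspace is a proper subspace that is stable under the family and meets $N$ non-trivially, so the induction hypothesis applies. The eigenvalues are non-negative because $N\cap-N=0$.
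\end{proof}

\section{Totally Geodesic Subvarieties and their Limits}\label{LIM}

In this section $S$ is of pre-abelian type and $\Gamma$ is torsion free.

\subsection{Geodesic Pairs}

\begin{definition}
A \emph{geodesic pair} $(H,Y)$ consists of a non-trivial $\Q$-subgroup $H\subseteq G$ of non-compact type and an orbit $Y=H(\R)^+x\subseteq D$ such that $x(\mathbb S)$ normalizes $H_\R$.
\end{definition}

Such a $Y$ is a complex totally geodesic submanifold. By Moonen \cite[Theorem 4.3]{Moonen}, the totally geodesic subvarieties of $S$ of positive dimension are the images of these $Y$, and the special ones are those that contain a special point.

For $H\subseteq G$ of non-compact type, $\Gamma_H=\Gamma\cap H(\R)^+$ is a lattice in $H(\R)^+$, and the map $\Gamma_H\bs H(\R)^+\to\Gamma\bs G(\R)^+$ is proper. Let $\mu_H$ be the image of the invariant probability measure.

Let $\eta$ be a closed $2d$-form on $S$ with compact support and let $\xi\in\bigwedge^{2d}T_xD$. Then $\eta_\xi(g)=\eta_{gx}(g\xi)$ is a continuous function on $\Gamma\bs G(\R)^+$ with compact support. If $(H,Y)$ is a geodesic pair with $\dim_\C Y=d$, we call the positively oriented unit vector $\xi\in\bigwedge^{2d}T_xY$ the \emph{tangent vector} of $Y$ at $x$. The normalized class $u(H,Y)$ of the image of $Y$ is then given by
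\begin{equation}\label{ClassFormula}
u(H,Y)(\eta)=\frac{1}{\vol(\Gamma_H\bs Y)}\int_{\Gamma_H\bs Y}\eta=\int\eta_\xi\,d\mu_H .
\end{equation}

\subsection{Rigid Subgroups}

\begin{definition}
A $\Q$-subgroup $L\subseteq G$ of non-compact type is \emph{rigid} if its centralizer in $G(\R)$ is compact. We put $D_L=\{x\in D\mid\theta_x(\fl)=\fl\}$.
\end{definition}

A rigid subgroup lies in no proper parabolic $\Q$-subgroup. Otherwise it would lie in a Levi factor and be centralized by a non-trivial split torus.

\begin{lemma}\label{Orbit}
\leavevmode
\begin{enumerate}
\item[(1)] Let $x\in D$ and $y=\exp(A)x$ with $A\in\fp_x$. If $\theta_x$ and $\theta_y$ preserve a subalgebra $\fm\subseteq\mathfrak g$, then $A$ normalizes $\fm$.
\item[(2)] Let $L$ be rigid. If $x,y\in D_L$, then $A\in\fl$. The set $D_L$ is a single totally geodesic $L(\R)^+$-orbit, and $D_L\subseteq D_{L'}$ for every rigid $L'\supseteq L$.
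\end{enumerate}
\end{lemma}

\begin{proof}
We have $\theta_y\theta_x=\exp(2\operatorname{ad}A)$, and $\operatorname{ad}A$ is diagonalizable over $\R$. This gives (1). The normalizer of $\fl$ is the direct sum of $\fl$ and its centralizer, and both summands are stable under $\theta_x$. The centralizer belongs to a compact group and hence meets $\fp_x$ trivially. Thus $A\in\fl$. By Mostow \cite{Mostow}, some Cartan involution of $G_\R$ preserves both $L_\R$ and $L'_\R$. Hence $D_L\cap D_{L'}\ne\emptyset$, and the remaining assertions follow.
\end{proof}

Let $(H,Y)$ be a geodesic pair. Let $H'$ be the product of those $\Q$-simple factors of $Z_G(H)^0$ whose real points are not compact, and put $\hat H=HH'$. This enlargement corresponds to the non-factor subvarieties of Ullmo \cite{Ullmo}.

\begin{lemma}\label{Hull}
Let $x\in Y$ and let $\xi$ be the tangent vector of $Y$ at $x$.
\begin{enumerate}
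\item[(1)] The group $\hat H$ is rigid and is normalized by $x(\mathbb S)$.
\item[(2)] For $h'\in H'(\R)^+$ the pair $(H,h'Y)$ is geodesic and $u(H,h'Y)=u(H,Y)$. The manifolds $h'Y$ cover $D_{\hat H}$, and one of them has special image in $S$.
\item[(3)] One has $u(H,Y)(\eta)=\int\eta_\xi\,d\mu_{\hat H}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The connected normalizer $N=H\cdot Z_G(H)^0$ of $H$ is reductive and contains $x(\mathbb S)$. Its center commutes with $x(\mathbb S)$ and hence has compact real points. So $N$ is an almost direct product $\hat H\cdot C$ with $C(\R)$ compact. As $Z_G(\hat H)^0\subseteq N$, we get $Z_G(\hat H)^0=C$. This proves (1).

Clearly $(H,h'Y)$ is a geodesic pair. A path $h'_t$ from $1$ to $h'$ defines a homotopy $(t,y)\mapsto h'_ty$ of maps $\Gamma_H\bs Y\to S$. Since $H$ and $H'$ commute, all its tracks have the same length. Hence the homotopy is proper, and $u(H,h'Y)=u(H,Y)$. The union of the $h'Y$ is $D_{\hat H}=N(\R)^+x$. It contains a special point, because a maximal torus of $N_\R$ containing $x(\mathbb S)$ is $N(\R)^+$-conjugate to one defined over $\Q$. This proves (2).

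By (2) and \eqref{ClassFormula}, the integral $\int\eta_\xi(hh')\,d\mu_H(h)$ equals $u(H,Y)(\eta)$ for every $h'$. Averaging over $\Gamma_{H'}\bs H'(\R)^+$ gives (3).
\end{proof}

The next lemma is the only place where the hypothesis on $S$ is used.

\begin{lemma}\label{Classical}
Let $(H,Y)$ be a geodesic pair. Every rigid subgroup $L\supseteq\hat H$ is classical.
\end{lemma}

\begin{proof}
Let $x\in Y$. Then $x\in D_L$ by Lemma~\ref{Orbit}. Write $\fp_L=\fl\cap\fp_x=\bigoplus_w\fp_w$, where $w$ indexes the non-compact simple ideals $\fl_w$ of $\fl$. The $\fp_w$ are irreducible and pairwise non-isomorphic modules for the stabilizer of $x$ in $L(\R)^+$, and this stabilizer commutes with $J$. Hence the submodule $\fp_L\cap J\fp_L$ is a sum of certain $\fp_w$, each of which is stable under $J$. It contains the $J$-stable space $\hat\fh\cap\fp_x$.

Let $L'$ be a $\Q$-simple factor of $L$. As $\hat H$ is rigid, $L'$ does not centralize it. So the projection $\hat\fh\to\fl'$ is non-zero. It is defined over $\Q$ and hence injective on some $\Q$-simple factor, and that factor meets $\fp_x$ non-trivially. Therefore $\fp_w$ is stable under $J$ for some $\fl_w\subseteq\fl'$. Thus $\fl_w$ is of Hermitian type, and the $i$-eigenspace $\fp^+_w$ of $J$ on $\fp_{w,\C}$ lies in the $i$-eigenspace $\fp_x^+$.

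A symplectic embedding of $(G_1,X_1)$ gives a faithful representation $V$ of $\operatorname{Lie}G$ over $\Q$. Since $V$ has only two Hodge types, $\fp^+_x\fp^+_xV_\C=0$. Let $\mu$ be the minuscule coweight of $\fl_{w,\C}$ that defines $\fp_w^+$. An irreducible $\fl_{w,\C}$-module is generated under $\fp_w^+$ by its lowest $\mu$-eigenspace. So $\mu$ has at most two eigenvalues on each irreducible constituent of $V_\C$, and at least one constituent is non-trivial.

By Satake's classification \cite[1.3.7--1.3.9]{Deligne}, no such non-trivial module exists in types $E_6$ and $E_7$. In type $D_4$ its highest weight belongs to one of the two extremal nodes different from the node of $\mu$. Write $L'^{\rm ad}=\Res_{F/\Q}L''$ with $L''$ absolutely simple, so that $w$ is a real embedding of $F$. As $V$ is defined over $\Q$, the set of highest weights that occur is stable under $\operatorname{Aut}(\C/wF)$. Hence the Galois group of $F$ is not transitive on the three extremal nodes, and $L''$ is not a triality form.
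\end{proof}

\subsection{Limits of Normalized Classes}

Let $L$ be rigid. A \emph{type} for $L$ is a set $\tau=\{lY_0\mid l\in L(\R)^+\}$, where $(H_0,Y_0)$ is a geodesic pair with $H_0\subseteq L$ and $Y_0\subseteq D_L$. Let $\mathcal Z(L,\tau)$ be the set of geodesic pairs $(H,Y)$ with $H\subseteq L$ and $Y\in\tau$. Define $u(L,\tau)\in H^{2n-2d}(S,\R)$, where $d=\dim_\C Y_0$, by
\[
u(L,\tau)(\eta)=\int\eta_\xi\,d\mu_L ,
\]
with $\xi$ a tangent vector of a member of $\tau$. All these vectors form one $L(\R)^+$-orbit, so the choice does not matter.

We recall two results from homogeneous dynamics.

\begin{theorem}\label{Dynamics}
\leavevmode
\begin{enumerate}
\item[(1)] (Dani--Margulis) There is a compact set $\Omega\subset D$ that meets $\Gamma D_L$ for every rigid $L$.
\item[(2)] (Mozes--Shah) Every sequence of rigid subgroups has a subsequence $(L_i)$ for which $\mu_{L_i}$ converges weakly to $\mu_L$, where $L$ is a rigid subgroup containing all $L_i$.
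\end{enumerate}
\end{theorem}

\begin{proof}
By \cite[Lemme 4.4]{CU} there is a compact subset $C$ of $\Gamma\bs G(\R)^+$ that meets $\Gamma\gamma F(\R)^+$ whenever $\gamma\in G(\Q)^+$ and $F$ is of non-compact type and lies in no proper parabolic $\Q$-subgroup. Fix $x_0\in D$ and a compact neighborhood $W$ of $1$ in $G(\R)^+$. Write a point of $D_L$ as $\gamma wx_0$ with $\gamma\in G(\Q)^+$ and $w\in W$. Taking $F=\gamma^{-1}L\gamma$, we see that the image of $D_L$ in $S$ meets $CWx_0$. This gives (1).

By \cite[Proposition 2.5, Lemmes 2.1 and 2.2]{CU} we obtain (2) for a connected $\Q$-subgroup $L$ whose radical is unipotent. As $L$ contains $L_i$, it lies in no proper parabolic $\Q$-subgroup and is therefore semisimple. It is of non-compact type by \cite[Lemme 2.3]{CU}, and its centralizer is contained in that of $L_i$.
\end{proof}

\begin{proposition}\label{Limit}
Every sequence of totally geodesic subvarieties of dimension $d\ge1$ has a subsequence $(Z_i)$ with the following property. There are a classical rigid subgroup $L$, a type $\tau$, and pairs $(H_i,Y_i)\in\mathcal Z(L,\tau)$ such that $u(Z_i)=u(H_i,Y_i)$ and $u(Z_i)\to u(L,\tau)$.
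\end{proposition}

\begin{proof}
Choose geodesic pairs $(H_i,Y_i)$ for the $Z_i$. Translation by $\Gamma$ or by $H_i'(\R)^+$ does not change their normalized classes. By Theorem~\ref{Dynamics}(1) and Lemma~\ref{Hull}(2) we may therefore assume that $Y_i$ contains a point $x_i\in\Omega$. After passing to a subsequence, $\mu_{\hat H_i}\to\mu_L$ for a rigid $L$ containing all $\hat H_i$. Then $Y_i\subseteq D_L$ by Lemma~\ref{Orbit}, and $L$ is classical by Lemma~\ref{Classical}.

Let $\fm_i$ be the sum of the non-compact simple ideals of $\fh_i$. The corresponding connected Lie group is transitive on $Y_i$. The semisimple subalgebras of $\fl$ fall into finitely many $L(\R)^+$-conjugacy classes \cite{Richardson}. So we may assume that $\operatorname{Ad}(g_i)\fm_i=\fm_1$ for some $g_i\in L(\R)^+$. The points $g_ix_i$ and $x_1$ lie in $D_L$, and their Cartan involutions preserve $\fm_1$. By Lemma~\ref{Orbit} we have $g_ix_i=\exp(A_i)x_1$, where $A_i\in\fl$ normalizes $\fm_1$. Hence $g_iY_i=\exp(A_i)Y_1$, and all $Y_i$ belong to one type $\tau$.

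Let $\xi$ be the tangent vector of $Y_1$ at $x_1$. The tangent vector of $Y_i$ at $x_i$ is $l_i\xi$ for some $l_i\in L(\R)^+$. As $l_ix_1\in\Omega$, we may assume that $l_i$ converges to some $l$. Since $\eta_\xi$ is continuous with compact support, Lemma~\ref{Hull}(3) gives
\[
u(Z_i)(\eta)=\int\eta_\xi(gl_i)\,d\mu_{\hat H_i}(g)\longrightarrow\int\eta_\xi(gl)\,d\mu_L(g)=u(L,\tau)(\eta).\qedhere
\]
\end{proof}

\section{Non-negative Systems of Hecke Eigenvalues}\label{HECKE}

\subsection{Hecke Operators}\label{HeckeOp}

Let $\bar L=\prod_j\Res_{F_j/\Q}L_j$ be a classical adjoint group with symmetric space $D_L$. Let $K=\prod_{j,v}K_v$ be a neat compact open subgroup of $\bar L(\A_f)$, where $v$ runs through the finite places of $F_j$. We put
\[
M=\bar L(\Q)^+\bs\bigl(D_L\times\bar L(\A_f)/K\bigr).
\]
Let $\Sigma_j$ be the set of finite places of $F_j$ at which $L_j$ is split and $K_v$ is hyperspecial. For $v\in\Sigma_j$ and $a\in L_j(F_{j,v})$ define
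\begin{equation}\label{DefHecke}
(T_a\psi)(\cdot,b)=\int_{K_v}\psi(\cdot,bka)\,dk\qquad(b\in\bar L(\A_f)),
\end{equation}
where $dk$ has total mass one. These operators commute, and they act on the finite-dimensional spaces $H^\bullet(M,\C)$ and $H_c^\bullet(M,\C)$. If $a\mapsto\lambda(a)$ is a system of eigenvalues, its restriction to each $L_j(F_{j,v})$ is a zonal spherical function.

\subsection{Non-negative Spherical Functions}

The following is the $p$-adic form of a well-known fact about positive spherical functions.

\begin{lemma}\label{Satake}
Let $\pi$ be an irreducible unramified representation of a split reductive $p$-adic group whose zonal spherical function $\varphi$ is non-negative. Then $\pi$ is the spherical constituent of the normalized induction of an unramified character $\chi$ with values in $\R_{>0}$.
\end{lemma}

\begin{proof}
Let $\chi$ be a character of the split torus $T$ that gives rise to $\pi$, let $TN$ be a Borel subgroup, and let $I$ be the associated Iwahori subgroup, with idempotent $e_I$. Let $T^+\subset T$ be the monoid of elements that contract $I\cap N$. The operators $U_t=e_I\pi(t)e_I$ define an action of $T^+$ on $\pi^I$. Under the isomorphism of $\pi^I$ with the Jacquet module they correspond to the action of $T$. So their systems of eigenvalues are among the characters $\delta^{1/2}\cdot w\chi$, where $\delta$ is the modulus character and $w$ lies in the Weyl group \cite[\S2]{Casselman}.

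Write $\varphi(g)=\langle\pi(g)v_0,\tilde v_0\rangle$ with spherical vectors $v_0$ and $\tilde v_0$. The functions $t\mapsto\langle U_tv,\tilde v_0\rangle$ on $T^+$, for $v\in\pi^I$, form a quotient of $\pi^I$ on which $T^+$ acts by translation. The cone of non-negative functions in this space is stable under translation and contains $\varphi|_{T^+}\ne0$. By Lemma~\ref{PF}, one of the characters $\delta^{1/2}\cdot w\chi$ is non-negative on $T^+$. As $T^+$ generates $T$, the character $\chi$ is positive.
\end{proof}

\subsection{Transfer to General Linear Groups}

Let $F$ be a number field and let $U$ be an inner form of a quasi-split general linear, unitary, symplectic or special orthogonal group over $F$. In the unitary case let $E$ be the defining quadratic extension, and otherwise let $E=F$. Let $r$ be the standard representation of the dual group of $U$.

\begin{theorem}[Arthur, Shin]\label{Transfer}
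For every automorphic representation $\pi$ of $U(\A_F)$ there are cuspidal automorphic representations $\sigma_i$ of $\GL_{n_i}(\A_E)$, with $\sum n_i=\dim r$, such that the following holds.
\begin{enumerate}
\item[(1)] For almost all finite places $v$ of $F$ at which $U$ is split and all places $w\mid v$ of $E$, the Satake parameters of the $\sigma_{i,w}$ together form the image under $r$ of the Satake parameter of $\pi_v$.
\item[(2)] At every complex embedding of $E$, the infinitesimal characters of the $\sigma_i$ together form the image under $r$ of the infinitesimal character of $\pi$.
\end{enumerate}
In the unitary case, $r$ is replaced by its dual for one member of each pair of conjugate places or embeddings.
\end{theorem}

For discrete $\pi$ on the unitary, symplectic and orthogonal groups this is the main theorem of \cite{Shin}, whose hypothesis is supplied by \cite{HD}. For discrete $\pi$ on inner forms of general linear groups it is the Jacquet--Langlands correspondence \cite{BRe}. The general case follows from these two. Indeed, every automorphic representation, of $U$ or of a general linear group, is a constituent of a representation induced from a cuspidal one \cite{Langlands}. A Levi subgroup of $U$ is a product of inner forms of general linear groups over $E$ and of at most one smaller group of the same kind as $U$. Finally, normalized induction is compatible with Satake parameters and infinitesimal characters.

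\subsection{The Positivity Theorem}

\begin{theorem}\label{Positivity}
Let $\lambda$ be a system of eigenvalues of the operators \eqref{DefHecke} that occurs in $H^\bullet(M,\C)$ or in $H^\bullet_c(M,\C)$. Suppose that $\lambda(a)\ge0$ for all $a$. Then for every $j$ and almost all $v\in\Sigma_j$ one has $\lambda=1$ on the image of $L_j^{\rm sc}(F_{j,v})$.
\end{theorem}

\begin{proof}
Poincar\'e duality replaces $\lambda(a)$ by $\lambda(a^{-1})$, so we may assume that $\lambda$ occurs in $H^\bullet(M,\C)$. By Franke \cite[Theorem 18]{Franke}, this cohomology is computed by the automorphic forms whose generalized infinitesimal character is that of the trivial representation. Hence $\lambda$ is the system of eigenvalues of such a form.

Fix $j$ and put $F=F_j$. As $L_j$ is classical, it is the adjoint group of a group $U$ as above. Pull back a suitable translate of our form to $U(\A_F)$. We obtain an automorphic representation $\pi$ with the infinitesimal character of the trivial representation such that, for almost all $v\in\Sigma_j$, the spherical function of $\pi_v$ is the pullback of $\lambda$. It suffices to show that almost all of these $\pi_v$ are trivial.

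Apply Theorem~\ref{Transfer} and write $\sigma_i=\sigma_i^0\otimes\lvert\det\rvert^{s_i}$ with $\sigma^0_i$ unitary and $s_i\in\R$. Let $\Sigma'$ be the set of places of $E$ above $\Sigma_j$, with the finitely many exceptional places removed. Up to a set of density zero, $\Sigma'$ is the set of places that split in an extension $E'/E$ of degree at most $2$. Here $E'$ is the discriminant field in the even orthogonal case, and $E'=E$ otherwise.

By Lemma~\ref{Satake}, the Satake parameter $t_{i,w}$ of $\sigma^0_{i,w}$ has positive eigenvalues for $w\in\Sigma'$. Their product is $1$, because the central character is unitary. The inequality of the arithmetic and geometric means gives $\operatorname{tr}t_{i,w}\ge n_i$. On the other hand, the partial Rankin--Selberg $L$-function of $\sigma_i^0$ and its dual converges for $s>1$ and has a simple pole at $s=1$ \cite{JS}. Its logarithm has non-negative coefficients. Writing $q_w$ for the cardinality of the residue field, we get
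\[
n_i^2\sum_{w\in\Sigma'}q_w^{-s}\le\sum_{w\in\Sigma'}\lvert\operatorname{tr}t_{i,w}\rvert^2q_w^{-s}\le\log\frac1{s-1}+O(1)\qquad(s\to1^+).
\]
As $\Sigma'$ has density at least $1/2$, we have $n_i^2\le2$ and hence $n_i=1$.

Thus $\sigma_i^0$ is a unitary Hecke character with $t_{i,w}=1$ for $w\in\Sigma'$. Its composition with the norm of $E'/E$ is trivial at a set of places of density one. So the $L$-function of this composition has a pole at $s=1$, and the composition is trivial. In particular $\sigma_i^0$ has finite order, and the infinitesimal character of $\sigma_i$ is $s_i$ at every embedding.

Let $\rho$ be half the sum of the positive roots of $U$. By Theorem~\ref{Transfer}(2), the $s_i$ are the eigenvalues of $\rho$ in the representation $r$. This multiset is stable under $s\mapsto-s$. For almost all $v\in\Sigma_j$, the Satake parameter of $\pi_v$ therefore has the same eigenvalues in $r$ as the parameter $q_v^\rho$ of the trivial representation. These eigenvalues determine the Weyl orbit of $q_v^\rho$. In type $D$ this uses that one coordinate of $\rho$ is zero. Hence $\pi_v$ is trivial.
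\end{proof}

\section{Finite Generation}\label{MAIN}

\subsection{The Limits are Interior Points}

We return to the notation and the hypotheses of Section~\ref{LIM}.

\begin{proposition}\label{Interior}
Let $L$ be a classical rigid subgroup and let $\tau$ be a type for $L$. Then $u(L,\tau)$ lies in the relative interior of the convex hull of the classes $u(H,Y)$ with $(H,Y)\in\mathcal Z(L,\tau)$.
\end{proposition}

\begin{proof}
Let $\eta$ be a closed $2d$-form on $S$ with compact support and put $c=u(L,\tau)(\eta)$. Suppose that
\begin{equation}\label{Ineq}
u(H,Y)(\eta)\ge c\qquad\text{for all }(H,Y)\in\mathcal Z(L,\tau).
\end{equation}
By the separation theorem we have to show that equality always holds.

\emph{Step 1: A Hecke module of periods.} We apply Subsection~\ref{HeckeOp} to $\bar L=L^{\rm ad}$ and an arbitrary $K$ as there. The action of $L(\R)^+$ on $D_L$ factors through $\bar L(\R)^+$, and $a\in\bar L(\Q)^+$ acts on $\mathcal Z(L,\tau)$ by $a(H,Y)=(aHa^{-1},aY)$. Fix $Y_0\in\tau$ and a tangent vector $\xi$ of $Y_0$. Put
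\[
Q=\bar L(\Q)^+\bs\bigl(\bar L(\R)^+\times\bar L(\A_f)/K\bigr).
\]
This space has finite volume and finitely many components. A $2d$-form $\beta$ on $M$ defines the function $\beta_\xi(g,b)=\beta(g\xi,b)$ on $Q$. Let $\mathcal E$ be the space of all functions $\beta_\xi+e$ that have mean zero on every component of $Q$, where $\beta$ is real and closed with compact support and $e$ is real and locally constant. The $T_a$ preserve $\mathcal E$, because they and their adjoints preserve the locally constant functions.

Let $\mathcal P$ be the set of triples $(H,l,b)$ with $l\in\bar L(\R)^+$, $b\in\bar L(\A_f)/K$ and $(H,lY_0)\in\mathcal Z(L,\tau)$. For $\psi\in\mathcal E$, the function $h\mapsto\psi(hl,b)$ on $H(\R)^+$ is bounded and left invariant under an arithmetic subgroup $\Lambda$. Let $(P\psi)(H,l,b)$ be its mean over $\Lambda\bs H(\R)^+$. Formula \eqref{DefHecke} also defines operators $T_a$ on functions on $\mathcal P$, and $P$ commutes with them.

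The contribution of $\beta$ to $P\psi$ is its normalized integral along the proper map $\Lambda\bs lY_0\to M$, $y\mapsto(y,b)$. By Stokes' theorem it depends only on the class of $\beta$. Thus $P\mathcal E$ is a subquotient of the Hecke module $H^{2d}_c(M,\R)\oplus H^0(M,\R)$.

\emph{Step 2: The only non-negative function in $P\mathcal E$ is zero.} The non-negative functions form a closed cone without lines, and the $T_a$ preserve it. Suppose that it is not zero. Lemma~\ref{PF} gives $\psi\in\mathcal E$ such that $f=P\psi$ is non-zero and $T_af=\lambda(a)f$ with $\lambda(a)\ge0$. By Theorem~\ref{Positivity} there is for each $j$ a place $v_j\in\Sigma_j$ such that $T_af=f$ for all $a$ in the image $R_j$ of $L_j^{\rm sc}(F_{j,v_j})$.

Let $\mathcal S$ be the convex hull of the semigroup generated by these $T_a$. Its members fix $f$ and are contractions of $L^2(Q)$. The closure of the convex set $\mathcal S\psi$ has a unique element $\psi_\infty$ of minimal norm, and $\psi_\infty$ is fixed by $\mathcal S$. Choose $T_i\in\mathcal S$ with $T_i\psi\to\psi_\infty$ in $L^2(Q)$. The $T_i$ do not increase the supremum norm and commute with right translation by $\bar L(\R)^+$. So the functions $T_i\psi$ are uniformly bounded and equicontinuous. Hence $\psi_\infty$ is continuous and the convergence is pointwise.

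View $\psi_\infty$ as a function on $\bar L(\Q)^+\bs(\bar L(\R)^+\times\bar L(\A_f))$. For $a\in R_j$, the equation $T_a\psi_\infty=\psi_\infty$ expresses it as an average of translates of the same $L^2$-norm. By strict convexity, $\psi_\infty$ is right invariant under $R_j$. As $R_j$ is normal in $\bar L(\A)$, it is also left invariant under $R_j$. By strong approximation, $L_j^{\rm sc}(F_j)L_j^{\rm sc}(F_{j,v_j})$ is dense in $L_j^{\rm sc}(\A_{F_j})$. So $\psi_\infty$ is left invariant under the image $\bar L(\R)^+$ of $L^{\rm sc}(\R)$, that is, it is locally constant on $Q$. It has mean zero on every component, hence $\psi_\infty=0$. Dominated convergence now gives $f=P(T_i\psi)\to0$ pointwise, a contradiction.

\emph{Step 3: Passage from $S$ to $M$.} Let $\Delta=\bar L(\Q)^+\cap K$, so that $M^0=\Delta\bs D_L$ is a component of $M$. The intersection $\Delta'$ of $\Delta$ with the image of $\Gamma_L$ has finite index in $\Delta$, because both groups are arithmetic. The form
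\[
\beta=\frac1{[\Delta:\Delta']}\sum_{\delta\in\Delta'\bs\Delta}\delta^*(\eta|_{D_L})
\]
descends to a closed form with compact support on $M^0$, and we extend it by zero to $M$. Let $e$ be equal to $-c$ over $M^0$ and zero elsewhere. The mean of $\beta_\xi$ over the component $\Delta\bs\bar L(\R)^+$ is $c$, so $\psi=\beta_\xi+e$ lies in $\mathcal E$.

If $b\notin\bar L(\Q)^+K$, then $(P\psi)(H,l,b)=0$. If $b=a^{-1}K$ with $a\in\bar L(\Q)^+$, then
\[
(P\psi)(H,l,b)=\frac1{[\Delta:\Delta']}\sum_{\delta\in\Delta'\bs\Delta}\Bigl(u\bigl(\delta a(H,lY_0)\bigr)(\eta)-c\Bigr).
\]
By \eqref{Ineq} all terms are non-negative, and by Step 2 they all vanish. The terms with $a=\delta=1$ give equality in \eqref{Ineq}.
\end{proof}

The averaging in Step 3 is the reason why $\Gamma$ need not be a congruence subgroup.

\subsection{The Main Theorem}

\begin{theorem}\label{Main}
Let $S=\Gamma\bs D$ be of pre-abelian type, with $\Gamma$ any arithmetic subgroup, and let $d\ge1$. The convex hull of the normalized classes of the totally geodesic subvarieties of dimension $d$ is the convex hull of the normalized classes of finitely many special subvarieties.
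\end{theorem}

\begin{proof}
Let $S'\to S$ be the covering given by a torsion free subgroup of finite index. Push-forward maps the set of normalized classes for $S'$ onto the one for $S$, and images of special subvarieties are special. So we may assume that $\Gamma$ is torsion free.

Let $A\subset\R\oplus H^{2n-2d}(S,\R)$ be the set of all $(1,u(Z))$. By Lemma~\ref{Hull}(2), each element of $A$ comes from a special subvariety. In particular $A$ is countable. Given a sequence in $A$, choose a subsequence and $(L,\tau)$ as in Proposition~\ref{Limit}, and let $B\subseteq A$ be the subset defined by $\mathcal Z(L,\tau)$. The subsequence lies in $B$ and converges to $(1,u(L,\tau))$. By Proposition~\ref{Interior}, this point is in the relative interior of the cone generated by $B$. Now apply Lemma~\ref{Criterion}.
\end{proof}

A rational vector that is a non-negative real combination of rational vectors is also a non-negative rational combination of them. This gives the last assertion of Theorem~\ref{IntroMain}.

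\section{Applications}\label{APP}

\subsection{Tautological Special Cycles}

\begin{corollary}\label{Taut}
Let $S$ be of pre-abelian type and let $Z_1\subseteq S$ be special of dimension $d\ge1$. There are special subvarieties $Z_2,\dots,Z_m$ of dimension $d$ and positive integers $a_1,\dots,a_m$ such that $\sum a_i[Z_i]$ is tautological.
\end{corollary}

\begin{proof}
We may assume that $\Gamma$ is torsion free. The group $G$ is rigid, and it is classical by Lemma~\ref{Classical}. Let $\tau$ be the type for $G$ defined by $Z_1$. Averaging $\xi$ over the stabilizer of its base point shows that $u(G,\tau)$ is the class of a $G(\R)^+$-invariant form. By Chern--Weil theory, the classes of invariant forms are the real linear combinations of rational tautological classes.

By Proposition~\ref{Interior} and Lemma~\ref{Hull}(2) we can write $u(G,\tau)=\sum b_i[Z_i]$ with special $Z_i$, including $Z_1$, and real $b_i>0$. The vectors $(a_i)\in\R^m$ for which $\sum a_i[Z_i]$ is the class of an invariant form make up a subspace defined over $\Q$. It contains $(b_i)$, and hence a vector of positive integers.
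\end{proof}

\subsection{Ball Quotients}

\begin{corollary}\label{Ball}
Let $S$ be the quotient of the complex $n$-ball by a lattice in $\PU(n,1)$. The classes of the totally geodesic subvarieties of $S$ of dimension $d$ generate a rational polyhedral cone.
\end{corollary}

\begin{proof}
We use induction on $n$ and may assume $0<d<n$. Adjoint Shimura data of type $A$ are of abelian type \cite[2.3.10]{Deligne}, so Theorem~\ref{Main} covers the arithmetic lattices. If the lattice is not arithmetic, then $S$ has only finitely many maximal proper totally geodesic subvarieties of positive dimension (\cite{BFMS}, \cite{BU}). Their normalizations are ball quotients of smaller dimension, and the cone for $S$ is the sum of the push-forwards of their cones.
\end{proof}

\subsection{Special Cycles of Codimension Two in the Chow Group}

Let $k>4$ with $k\equiv2\bmod4$, and let $M_k$ be the space of Siegel modular forms of weight $k$ for $\operatorname{Sp}_4(\mathbb Z)$ with real Fourier coefficients. In this subsection $T=(n,r,m)$ denotes the half-integral matrix $\left(\begin{smallmatrix}n&r/2\\ r/2&m\end{smallmatrix}\right)$, and $c_T\in M_k^*$ is the corresponding Fourier coefficient. It depends only on the $\GL_2(\mathbb Z)$-class of $T$.

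\begin{theorem}\label{Zuffetti}
The cone generated by the $c_T$ with $T>0$ is generated by finitely many of them. The same holds for Kudla's special cycles $Z(T)$, $T>0$, in $\operatorname{CH}^2\otimes\,\Q$ of an orthogonal Shimura variety attached to an even unimodular lattice of signature $(b,2)$ with $b>2$.
\end{theorem}

\begin{proof}
For $k=1+b/2$, the assignment $c_T\mapsto Z(T)$ extends to a linear map by the modularity theorem of Bruinier and Raum \cite{BR}. So it suffices to prove the first assertion. We will use that an elliptic cusp form $h$, of integral or half-integral weight, vanishes if its coefficients are non-negative. Indeed, $h(iy)$ is then non-negative, increases as $y$ decreases to $0$, and tends to $0$.

We first recall the Eisenstein part of a Fourier--Jacobi coefficient (compare \cite{BD}, \cite{Zu1}). Let $e_m(n,r)$ be the coefficients of the Jacobi Eisenstein series $E_{k,m}$, computed in \cite[\S2]{EZ}. If $4nm=r^2$, then $e_m(n,r)$ is $1$ for $2m\mid r$ and $0$ otherwise. If $4nm>r^2$, then $-e_m(n,r)/(4nm-r^2)^{k-3/2}$ lies between two positive constants depending only on $k$ and $m$. The sign comes from $k\equiv2\bmod4$.

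Define $v_m\in M_k^*$ for $m\ge1$ recursively by
\begin{equation}\label{Defv}
\sum_{t^2\mid m}v_{m/t^2}=-c_{(0,0,m)} .
\end{equation}
Let $\phi_m$ be the $m$-th Fourier--Jacobi coefficient of $F\in M_k$. We claim that
\[
\phi_m(\tau,z)+\sum_{t^2\mid m}v_{m/t^2}(F)\,E_{k,m/t^2}(\tau,tz)
\]
is a cusp form. A singular index can be written as $(n,r,m)=c\cdot(x^2,2xy,y^2)$ with $x,y$ coprime and $y>0$. At this index the coefficient of $\phi_m$ is $c_{(0,0,c)}(F)$. The coefficient of $E_{k,m/t^2}(\tau,tz)$ is $1$ if $y\mid t$ and $0$ otherwise. So the claim follows from \eqref{Defv} for $c=m/y^2$.

Put $I(m,r)=\{t\ge1: t^2\mid m,\ t\mid r\}$. For $4nm>r^2$ we obtain
\begin{equation}\label{Expand}
c_{(n,r,m)}(F)=\sum_{t\in I(m,r)}v_{m/t^2}(F)\,\lvert e_{m/t^2}(n,r/t)\rvert+b_{m,r}(n).
\end{equation}
By the theta decomposition \cite[\S5]{EZ}, $\sum_nb_{m,r}(n)q^{n-r^2/4m}$ is a cusp form of weight $k-\frac12$. Hecke's bound gives $b_{m,r}(n)=o(n^{k-3/2})$. As $I(m,1)=\{1\}$, we deduce:
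\begin{enumerate}
\item[(a)] If $c_{(n,1,m)}(F)\ge0$ for all $n\ge1$, then $v_m(F)\ge0$.
\item[(b)] If $v_{m/t^2}(F)=0$ for all $t\in I(m,r)$ and $c_{(n,r,m)}(F)\ge0$ for all $n>r^2/4m$, then these coefficients vanish.
\end{enumerate}

We now check the hypothesis of Lemma~\ref{Criterion}. Consider a sequence of positive definite $T_i=(n_i,r_i,m_i)$, which we may take reduced, so that $0\le r_i\le m_i\le n_i$. A constant subsequence satisfies the hypothesis trivially. Otherwise a subsequence falls under one of two cases.

Suppose that $(m_i,r_i)=(m,r)$ is constant and $n_i\to\infty$. By \eqref{Expand}, a subsequence of $n_i^{3/2-k}c_{T_i}$ converges to $\beta=\sum_{t\in I(m,r)}w_tv_{m/t^2}$ with all $w_t>0$. Let $B$ consist of the $c_T$ with $T>0$ of the form $(n,r,m)$ or $(n,1,m/t^2)$, where $t\in I(m,r)$. Let $F$ be non-negative on $B$ with $\beta(F)=0$. By (a), each $v_{m/t^2}(F)$ with $t\in I(m,r)$ is non-negative and hence zero. By (b), $F$ vanishes on $B$. So $\beta$ lies in the relative interior of the cone generated by $B$.

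Suppose that $m_i\to\infty$. The coefficients of the Siegel Eisenstein series $E$ with constant term $1$ are positive of order $(\det T)^{k-3/2}$ for $T>0$. For a form with constant term zero they are $o((\det T)^{k-3/2})$ as the minimum of $T$ tends to infinity (\cite[Chapter 1]{Kitaoka}, see also \cite{BD}). Hence $c_{T_i}/c_{T_i}(E)$ converges to the constant term $\beta=c_{(0,0,0)}$. Let $B$ consist of all $c_T$ with $T>0$, and let $F$ be non-negative on $B$ with $\beta(F)=0$. By (a) and \eqref{Defv}, the elliptic cusp form $-\sum_mc_{(0,0,m)}(F)q^m$ has non-negative coefficients, so it vanishes. Then all $v_m(F)$ vanish, and $F$ vanishes on $B$ by (b). Again $\beta$ is a relative interior point.
\end{proof}

\section{Examples}\label{EX}

\subsection{Siegel Case}

Let $S=\mathcal A_g$. Its special subvarieties include the loci of abelian varieties with an abelian subvariety of given dimension and polarization type, the Hilbert modular varieties of all orders, and subvarieties that are not defined by endomorphisms, such as Mumford's curves. By Theorem~\ref{Main}, in each dimension $d$ one finite list of special subvarieties generates all their classes with non-negative coefficients. Moreover, for every $\eta\in H^{2d}_c(\mathcal A_g,\R)$ the function $Z\mapsto\vol(Z)^{-1}\int_Z\eta$ attains its maximum and its minimum on this list. By Corollary~\ref{Taut}, each of these subvarieties is a component of an effective special cycle whose class is a polynomial in the Chern classes $\lambda_1,\dots,\lambda_g$ of the Hodge bundle.

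\subsection{A Limit that is not Hermitian}\label{NonHerm}

Let $F$ be a real quadratic field, let $V$ be a quadratic space over $F$ of signature $(b,2)$ at both real places, with $b\ge5$ odd, and let $G=\Res_{F/\Q}\SO(V)$. Fix $e\in V$ whose norm is positive at the first place and negative at the second. Let $P\ni e$ be a plane that is positive definite at the first place and negative definite at the second. Then $H=\Res_{F/\Q}\SO(P^\perp)$ is rigid and defines a special subvariety of dimension $b-2$.

All these groups lie in the rigid subgroup $L=\Res_{F/\Q}\SO(e^\perp)$, and
\[
L(\R)=\SO(b-1,2)\times\SO(b,1).
\]
The $L(\Q)^+$-translates of one of these special subvarieties are dense in the image of $D_L$. The second factor of $D_L$ is a real hyperbolic space, so this image is not a complex subvariety. This is why Section~\ref{HECKE} treats arbitrary classical groups.

\end{document}
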